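\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\hn}{\mathcal H_n}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[Hecke returns and sup-norms of Siegel cusp forms]{Sharp bounds for Hecke returns and the sup-norm of holomorphic Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $L^2$-normalised Siegel Hecke eigenform of degree $n\ge3$ and weight $k$ is $O(k^{n(n+1)/4-cn})$ on compact sets, where $c>0$ is an absolute constant. The saving over the generic exponent thus grows linearly with the degree. We also solve the counting problem behind the amplification method: the number of rational symplectic matrices of height at most $N$ which move a given point to within $\delta$ of another is $O(N^{\epsilon}(N^n+N^{2n+1}\delta^{n(n+1)}))$, and both terms are needed. For small $\delta$ we show that the first term can only come from complex multiplication.
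\end{abstract}
\maketitle

\section{Introduction}

Let $S^n_k$ be the space of Siegel cusp forms of degree $n$ and weight $k$ for $\Gamma_n=\Sp(n,\Z)$, and let $\Omega$ be a compact subset of the Siegel upper half-space $\hn$. For $F\in S_k^n$ of Petersson norm one we study
\[
\|F\|_\Omega=\sup_{Z=X+iY\in\Omega}\det(Y)^{k/2}|F(Z)|
\]
as $k\to\infty$. The Bergman kernel gives the generic bound (see \cite{CL,DK})
\begin{equation}\label{generic}
\|F\|_\Omega\ll k^{n(n+1)/4},
\end{equation}
which is sharp for arbitrary cusp forms. The sup-norm problem asks how much can be saved in the exponent when $F$ is a Hecke eigenform.

The method for obtaining such savings is amplification, which Iwaniec and Sarnak \cite{IS} introduced into this problem. For holomorphic forms of degree one see \cite{Xia,DS}. In degree two, Das and Krishna \cite{DK} improved \eqref{generic} by an unspecified power of $k$ for forms orthogonal to the Saito--Kurokawa lifts, following work of Blomer and Pohl \cite{BP} on Maa{\ss} forms. The supremum over all of $\hn$ is studied in \cite{Bl,DK,CMS,Das}. For groups of arbitrary rank, power savings in the spectral aspect are due to Blomer and Maga \cite{BM} and Marshall \cite{Ma}; see \cite{BHMM} for non-spherical forms on $\mathrm{GL}(n)$. The explicit savings obtained by these methods in \cite{Gi,MZ} tend to zero as the rank grows.

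Our main theorem gives a saving in \eqref{generic} which tends to infinity with the degree.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Let $n\ge3$, let $\Omega\subset\hn$ be compact, and let $F\in S_k^n$ be an $L^2$-normalised Hecke eigenform. Then
\[
\|F\|_\Omega\ll_{n,\Omega}k^{\frac{n(n+1)}4-cn}.
\]
\end{thm}

The theorem is unconditional and includes all lifts. Its proof uses no bound towards the Ramanujan conjecture.

Amplification leads to the problem of counting Hecke returns, that is, rational matrices which nearly fix a point. Define the height of $\gamma\in\Sp(n,\Q)$ by
\[
H(\gamma)=[\Z^{2n}:\Z^{2n}\cap\gamma^{-1}\Z^{2n}],
\]
and let $\dist$ be the invariant distance on $\hn$ fixed in Section~\ref{notation}.

\begin{thm}\label{count}
Let $n\ge1$. For $Z,Z'\in\Omega$, $N\ge1$ and $0<\delta\le1$ we have
\[
\#\{\gamma\in\Sp(n,\Q): H(\gamma)\le N,\ \dist(\gamma Z,Z')\le\delta\}
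\ll_{n,\Omega,\epsilon}N^{\epsilon}\big(N^n+N^{2n+1}\delta^{n(n+1)}\big).
\]
\end{thm}

This is best possible up to $N^\epsilon$, for all $N$ and $\delta$. The second term is the order of the average over $Z'$. The first is attained at $Z=Z'=i1_n$, whose stabiliser contains $\asymp N^n$ rational matrices of height at most $N$; compare \cite{FMT}.

Let $t_p(F)$ be the eigenvalue of the normalised Hecke operator formed from the matrices of height $p$ (see \eqref{tpi}).

\begin{cor}\label{cond}
Let $n\ge1$ and $P=k^{n/4}$. Every $L^2$-normalised Hecke eigenform $F\in S^n_k$ satisfies
\[
\|F\|_\Omega\sum_{P<p\le2P}|t_p(F)|\ll_{n,\Omega,\epsilon} k^{\frac{n(n+1)}4+\epsilon}P^{1/2}.
\]
In particular, if the sum is at least $P^{1-o(1)}$, as one expects, then $\|F\|_\Omega\le k^{\frac{n(n+1)}4-\frac n8+o(1)}$.
\end{cor}

These savings should be compared with the natural limit of the method. An amplifier supported on primes of size $P$ involves about $P^{2n+1}$ translates of a point. Their reproducing kernels cannot be nearly orthogonal once $P^{2n+1}$ exceeds $\dim S^n_k\asymp k^{n(n+1)/2}$. This threshold corresponds to a saving of $n(n+1)/(8n+4)<n/8+1/16$. So Corollary~\ref{cond} comes within $1/16$ of it, and Theorem~\ref{main} reaches its order of magnitude. We have not optimised the constant $c$, which is effective but small. We obtain no saving of order $n^2$, and we do not treat the cusp.

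To dispense with a lower bound for $\sum|t_p(F)|$ we need to know when the first term of Theorem~\ref{count} can be attained.

\begin{thm}\label{inverse}
There is an absolute constant $c_1>0$ with the following property. Let $n\ge3$, $Z\in\Omega$ and $1\le N\le\delta^{-c_1n}$. Let $\mc S$ be the set of $\gamma\in\Sp(n,\Q)$ with $N/2<H(\gamma)\le N$ and $\dist(\gamma Z,Z)\le\delta$. Then there are a positive integer $D\ll_{n,\Omega} N^{O(1)}$ and an integral matrix $J$ with $J^2=-D$ such that:
\begin{enumerate}
\item[(i)] all but $O_{n,\Omega}(N^{n-1/60})$ elements of $\mc S$ commute with $J$;
\item[(ii)] for each $h$ prime to $2D$, the number of elements of $\mc S$ of height $h$ which commute with $J$ is $O_{n,\Omega,\epsilon}(h^{n-1+\epsilon})$.
\end{enumerate}
\end{thm}

\subsection{Discussion of the proofs}
A saving linear in $n$ requires heights of size $k^{cn}$, whereas the returns are only known to precision about $k^{-1/2}$. So Diophantine approximation cannot be applied to the entries of $\gamma$ as in \cite{BM,Ma}. We work instead with the graph of $\gamma$, which is a Lagrangian sublattice of $\Z^{4n}$ of covolume about $H(\gamma)$. This is the geometry of the doubling method of Garrett \cite{Ga} and B\"ocherer \cite{Bo}. Such a lattice typically has a basis of length $H(\gamma)^{1/2n}$, and this is a small power of $k$.

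For Theorem~\ref{count} we contract the graph by an element of $\U(n,n)$ and count Lagrangians of small covolume in the resulting lattice. We then average by means of a height function of the kind constructed by Eskin, Margulis and Mozes \cite{EMM}. The new point is that the exponents in this function depend on the rank of the sublattice, and can be chosen so that nothing is lost; see \eqref{theta}.

For Theorem~\ref{inverse} we fix a short vector $u$ of the graph. If the complex line through $u$ is not nearly rational, then the non-divergence theorem of Kleinbock and Margulis \cite{KM} shows that the graphs through $u$ are unusually far apart. (For the use of that theorem in counting rational points near manifolds, see \cite{Be}.) If all these lines are nearly rational, then the graph has exact complex multiplication. This last step uses only determinants of size at most five, and for this reason $c_1$ does not depend on $n$.

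As in \cite{IS}, the amplifier rests on the fact that $t_p$ and $t_p^2-1$ cannot both be small. As in \cite{Ma}, the primes depend on the point $Z$. However, the square of $t_p^2-1$ contains double cosets that Theorem~\ref{inverse} does not control. We avoid them by taking a high power of an amplifier whose terms are bounded from above.

\section{Notation and setting}\label{notation}

(1) Implied constants may depend on $n$, $\Omega$ and $\epsilon$. An \emph{exponent} written $O(1)$ is bounded absolutely. We put $m=2n$.

(2) We identify $V=\R^{m}$ with $\C^n$, so that the symplectic form $\omega$ is the imaginary part of the Hermitian product and the stabiliser of $i1_n$ is $K=\U(n)$. For $Z=g\langle i1_n\rangle$ and $Z'=g'\langle i1_n\rangle$ put $\dist(Z,Z')=\log\|g'^{-1}g\|$, with the operator norm. To $\gamma\in\Sp(n,\Q)$ we attach
\[
x=g'^{-1}\gamma g,\qquad \Lambda=g^{-1}\Z^m,\qquad\Lambda'=g'^{-1}\Z^m,\qquad\Lambda_x=\Lambda\cap x^{-1}\Lambda'.
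\]
The lattice $\Lambda_x$ has covolume $H(\gamma)$. If $\dist(\gamma Z,Z')\le\delta\le1$, then $x$ is within $O(\delta)$ of $K$. When $Z=Z'$ we take $g=g'$.

(3) Let $\Delta$ be a Euclidean lattice, with successive minima $\lambda_j(\Delta)$. For a rational subspace $W$ let $|W|$ be the covolume of $W\cap\Delta$, and put
\[
\alpha_j(\Delta)=\max\{|W|^{-1}:\dim W=j\},\qquad\alpha_0=1.
\]
We use Minkowski's second theorem and the transference bound $\lambda_{\max}(\Delta)\lambda_1(\Delta^*)\asymp1$ (see \cite{Ca}). We also use $|W\cap W'|\,|W+W'|\le|W|\,|W'|$. A ball of bounded radius contains $O(\max_j\alpha_j)$ lattice points.

(4) The double coset of $\gamma\in\Sp(n,\Q)$ contains a unique matrix $\diag(d_1,\dots,d_n,d_1^{-1},\dots,d_n^{-1})$ with positive integers $d_n\mid\dots\mid d_1$. Then $\Z^m/(\Z^m\cap\gamma^{-1}\Z^m)\cong\bigoplus\Z/d_j$. Put $d_j=1$ for $j>n$, and
\[
w(\gamma)=\prod\nolimits_j d_j^{-(n+1-j)}.
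\]
If $d_3=1$, then $w(\gamma)=H(\gamma)^{-n}d_2$ and $d_2^2\mid H(\gamma)$.

(5) A Hecke operator is a real bi-$\Gamma_n$-invariant function $T$ on $\Sp(n,\Q)$ supported on finitely many double cosets. It acts by $G\mapsto\sum_{\gamma\in\Gamma_n\backslash\Sp(n,\Q)}T(\gamma)G|_k\gamma$. These operators commute and are self-adjoint. We write $\widehat T(G)$ for the eigenvalue on an eigenform $G$.

For a prime $p$ let $\tau_\mu$ be the restriction of $w$ to the double coset with $d_j=p^{\mu_j}$. An eigenform has a Satake parameter in $\mathrm{SO}(2n+1,\C)$, with eigenvalues $1,\beta_1,\dots,\beta_m$. By Macdonald's formula (see \cite{Mac,Gr}),
\begin{equation}\label{satake}
\widehat\tau_\mu=\chi_\mu+\sum\nolimits_{\mu'<\mu}c_{\mu\mu'}(1/p)\chi_{\mu'}.
\end{equation}
Here $\chi_\mu$ is the irreducible character of highest weight $\mu$, and the $c_{\mu\mu'}$ are polynomials without constant term which do not depend on $p$. In particular the structure constants of the basis $\tau_\mu$ are bounded as $p$ varies.

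For $\mu=(i,0,\dots,0)$ with $i\ge1$, the double coset consists of $\deg\asymp p^{2ni}$ cosets. Put
\begin{equation}\label{tpi}
T_{p,i}=\deg^{-1/2}p^{ni}\tau_\mu,\qquad t_{p,i}=\widehat T_{p,i},\qquad T_p=T_{p,1},\qquad t_p=t_{p,1}.
\end{equation}
Then $T_{p,i}^2(1)=1$ and $T_{p,i}^2\ll_iw$. On the support of $T_{p,i}^2$ we have $H\mid p^{2i}$ and $d_3=1$, since an extension of two cyclic groups has two generators.

(6) Fix $Z\in\Omega$ and an orthonormal eigenbasis $\mc B$ of $S_k^n\neq0$, with $k$ large. For a function $\psi$ on $\mc B$ put
\[
\nu(\psi)=k^{-n(n+1)/2}\sum\nolimits_{G\in\mc B}\psi(G)\det(Y)^k|G(Z)|^2 .
\]
The Bergman kernel formula (see \cite{Kl,CL}) gives $\nu(\widehat T)=a_k\sum_\gamma T(\gamma)h_\gamma(Z)^k$, where $a_k\asymp1$ and $|h_\gamma(Z)|=\prod_j(\cosh r_j)^{-1}$. Here $e^{\pm r_j}$ are the singular values of $x$. There are $\ll N(Ne^t)^{m^2}$ matrices with $H(\gamma)\le N$ and $\dist(\gamma Z,Z)\le t$. Hence, if $T$ and the heights in its support are bounded by a fixed power of $k$, then
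\begin{equation}\label{pretrace}
\nu(\widehat T)\ll1+\sum_{\dist(\gamma Z,Z)\le\delta_k}|T(\gamma)|,\qquad\delta_k=k^{-1/2}\log k .
\end{equation}
In particular $\nu(1)\ll1$.

(7) We use the following case of \cite[Proposition 3.2 and Theorem 5.2]{KM}. Let $\Delta\subset\R^l$ be a lattice, let $\mc U$ be a Euclidean ball, and let $\psi$ be an affine map from $3^l\mc U$ to $\mathrm{GL}(l,\R)$. Suppose that for every non-zero primitive sublattice $\Delta_0$, the supremum over $\xi\in\mc U$ of the covolume of $\psi(\xi)\Delta_0$ is at least $b>0$. Then $\lambda_1(\psi(\xi)\Delta)\ge b'$ on at least half of $\mc U$, where $b'>0$ depends only on $b$ and the dimensions.

(8) Let $W$ be a real subspace of dimension $j$ of a complex vector space. There are complex linear coordinates $z_1,z_2,\dots$ such that the first $j$ of the functions $\Re z_1,\Im z_1,\Re z_2,\dots$ give an isomorphism $W\to\R^j$. This is clear for $j\le1$. For $j\ge2$ choose $z_1$ with $z_1(W)=\C$ and apply induction to $W\cap\ker z_1$. By compactness of the Grassmannian, the coordinates and the inverse of the isomorphism can be taken bounded uniformly in $W$.

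\section{Proof of Theorem~\ref{main} and Corollary~\ref{cond}}

Here we assume Theorems~\ref{count} and~\ref{inverse}, which are proved in Sections~\ref{average} and~\ref{cm}. Put $\eta=1/60$ and $N_0=k^{c_1n/3}$, and let $k$ be large.

\subsection{Two lemmas} Let $n\ge3$.

\begin{lem}\label{geom}
There is a positive integer $\mc D$, depending on $Z$ and $k$, with $\log\mc D\ll(\log k)^2$ and with the following property. Let $N\le N_0$. If $T\ll w$ is supported on matrices with $H\le N$, $(H,\mc D)=1$ and $d_3=1$, then $\nu(\widehat T)\ll N^{1/2-\eta}$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{inverse} with $\delta=\delta_k$ to each power of two $N'\le2N_0$, and let $\mc D$ be the product of the integers $2D$. Now use \eqref{pretrace}. As $w\le H^{-n+1/2}$, the exceptional elements in (i) contribute $\ll N^{1/2-\eta}$. By (ii) the others contribute
\[
\ll\sum_{h\le N}h^{n-1+\epsilon}\,h^{-n}\sum_{d^2\mid h}d\ll N^{2\epsilon}.\qedhere
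\]
\end{proof}

\begin{lem}\label{turan}
Let $r\ge1$, and let $p$ be large in terms of $r$ and $n$. Then on $\mc B$ we have
\[
t_p^{4r}\ll_r1+\sum_{2r\le i<2r+m}t_{p,i}^2 .
\]
\end{lem}

\begin{proof}
Let $\rho=|\beta_1|=\max|\beta_j|\ge1$, and write $\chi_i$ for $\chi_{(i,0,\dots,0)}$. By \eqref{satake} we have $t_p\ll\rho$, so we may assume $\rho\ge2$. The generating series of the $\chi_i$ is $(1+z)\prod_j(1-\beta_jz)^{-1}$. Therefore
\[
\prod_{j\ge2}(1-\beta_jz)\sum_{i\ge0}\chi_iz^i=\frac{1+z}{1-\beta_1z}.
\]
Comparing coefficients of $z^l$ with $l=2r+m-1$ gives $\rho^l\ll\sum_{0\le a<m}\rho^a|\chi_{l-a}|$. So $|\chi_i|\gg\rho^i$ for some $2r\le i\le l$. The lower terms in \eqref{satake} are $O_r(\rho^i/p)$. Hence $|t_{p,i}|\gg\rho^{2r}$.
\end{proof}

\subsection{The amplifier}
Put $r=60n$ and $P=k^{c_1/800}$, so that $(2P)^{4r+2m}\le N_0$. Let $\mc P$ be the set of primes in $(P,2P]$ which do not divide $\mc D$. Then $\#\mc P\gg P/\log P$. Choose $\mc B$ to contain $F$. For $p\in\mc P$ define
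\[
\phi_p=1-\frac{(t_p-t_p(F))^2}{1+t_p(F)^2}=\frac{1-t_p^2+2t_p(F)t_p}{1+t_p(F)^2}.
\]
We have
\[
\phi_p\le1,\qquad\phi_p(F)=1,\qquad\phi_p\ll1+t_p^2 .
\]
Moreover $\phi_p$ is the eigenvalue of an operator which is $O(w)$, and whose support has $H\in\{p,p^2\}$ and $d_3=1$. Consider the following functions on $\mc B$, where all primes run over $\mc P$:
\[
\mc A=\sum_p\phi_p,\qquad\mc Q=\sum_p\phi_p^2,\qquad\mc M=\max_p|\phi_p|,\qquad\mc E=\sum_{p_1<\dots<p_{2r}}\phi_{p_1}\cdots\phi_{p_{2r}}.
\]

The operators belonging to the summands of $\mc E$ have disjoint supports. So Lemma~\ref{geom} with $N=(2P)^{4r}$ gives
\begin{equation}\label{Ebound}
\nu(\mc E)\ll P^{2r-4r\eta}=P^{2r-4n}.
\end{equation}
By Lemma~\ref{turan}, and Lemma~\ref{geom} applied to $T_{p,i}^2$,
\begin{equation}\label{Mbound}
\nu(\mc M^{2r})\ll1+\sum_p\nu(t_p^{4r})\ll P^{1+(2r+m-1)(1-2\eta)}\le P^{2r-2n}.
\end{equation}

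By Newton's identities, $(2r)!\,\mc E-\mc A^{2r}$ is a linear combination of products of power sums of total degree $2r$, each containing a power sum of degree $l\ge2$. Such a power sum is at most $\mc Q^{l/2}$ in absolute value. Young's inequality therefore gives
\[
\mc A^{2r}\le2(2r)!\,\mc E+O(\mc Q^r).
\]
Since $\phi_p\le1$, we have $|\phi_p|\le2-\phi_p$, and so $\mc Q\le\mc M(2P+|\mc A|)$. Absorbing the term $\mc M^r|\mc A|^r$, we get
\[
\mc A^{2r}\le4(2r)!\,\mc E+O(\mc M^{2r}+P^r\mc M^r).
\]
Now \eqref{Ebound}, \eqref{Mbound} and the Cauchy--Schwarz inequality yield $\nu(\mc A^{2r})\ll P^{2r-n}$. As $\mc A(F)=\#\mc P$, positivity gives
\[
\det(Y)^k|F(Z)|^2\ll k^{n(n+1)/2}P^{-n}(\log P)^{2r}.
\]
This proves Theorem~\ref{main} with $c=c_1/2000$. \qed

\subsection{Proof of Corollary~\ref{cond}}
Let $T=(\sum_{P<p\le2P}\operatorname{sgn}(t_p(F))T_p)^2$. Then $T\ll PH^{-n}$, and $H\le4k^{n/2}$ on the support of $T$. For $N\ll k^{n/2}$ and $\delta=\delta_k$ the bound in Theorem~\ref{count} is $\ll N^nk^\epsilon$. So \eqref{pretrace} and a dyadic decomposition give $\nu(\widehat T)\ll Pk^{\epsilon}$. Keeping only the term $G=F$ proves the corollary. \qed

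\section{Counting Lagrangian sublattices}

In this section $m\ge1$ is arbitrary. Let $\R^{2m}$ carry its standard Euclidean and symplectic forms, and let $\Delta$ be a lattice which is self-dual for the symplectic form. The symbol $\perp$ refers to that form. We have $|W^\perp|=|W|$, so $\alpha_{2m-j}=\alpha_j$. If $W$ is rational and isotropic, then $\Delta$ induces a self-dual lattice in $W^\perp/W$. Let $E(\Delta,X)$ be the number of rational Lagrangian subspaces $L$ with $|L|\le X$.

\begin{prop}\label{lagr}
Let $X>0$ and $x_j=X\alpha_j(\Delta)$. Then
\begin{equation}\label{lagrbound}
E(\Delta,X)\ll_{m,\epsilon}(2+x_m)^\epsilon\sum_{j=0}^m\Big(x_j^{m+1-j}+x_j\,x_m^{(m-j)/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $e$ be a shortest non-zero vector of $\Delta$, of length $\ell=\ell_1$, and let $\Delta'$ be the lattice in $e^\perp/\R e$. Iterating this construction defines $\ell_1\ll\ell_2\ll\dots\ll\ell_m\ll1$. Put $a_j=(\ell_1\cdots\ell_j)^{-1}\le\alpha_j$. We prove \eqref{lagrbound} with $x_j=Xa_j$, together with the assertion that $E(\Delta,X)=0$ unless $x_m\gg1$.

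A plane lattice of covolume one has $O(1+X^2)$ primitive vectors of length at most $X$. This settles $m=1$. Let $m\ge2$. The numbers belonging to $\Delta'$ are $a_j'=\ell a_{j+1}$. There are $E(\Delta',X/\ell)$ Lagrangians which contain $e$, and both assertions for these follow by induction.

Suppose that $e\notin L$. Put $W=L\cap e^\perp$ and $L_0=W+\R e$. Then $L'=L_0/\R e$ is a Lagrangian for $\Delta'$, and $|L_0|=\ell|L'|$. We fix $L'$ and count the possible $L$. The hyperplane $W\subset L_0$ is the kernel of a primitive vector $\xi$ of the dual of $L_0\cap\Delta$. We have $|W|=|L_0||\xi|$, and $|\xi|\ge1/\ell$ because $\xi(e)\neq0$. In the plane $W^\perp/W$, the spaces $L_0$ and $L$ give independent primitive vectors of lengths $1/|\xi|$ and $|L|/|W|$. The product of these lengths is at least $1$. Hence
\[
X\ge|L|\ge|W||\xi|=|L_0||\xi|^2\ge|L'|/\ell .
\]
As $|L'|\gg1/a'_{m-1}$ by induction, this forces $x_m\gg1$. It also shows that $X/|W|\gg1$, so that there are $O(X^2/|W|^2)$ choices of $L$ for each $W$.

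By transference, the dual of $L_0\cap\Delta$ has $O(|L_0|\,t^m)$ vectors of length at most $t$ whenever $t\ge1/\ell$. We sum $X^2(|L_0||\xi|)^{-2}$ over $1/\ell\le|\xi|\le(X/|L_0|)^{1/2}$, and find that each $L'$ gives
\[
\ll(2+x_m)^\epsilon X\,(X/|L_0|)^{m/2}
\]
Lagrangians $L$. It remains to bound
\[
X\,\big(X/(\ell Y)\big)^{m/2}\,E(\Delta',Y)
\]
for each of the $O(\log(2+x_m))$ dyadic values $1/a'_{m-1}\ll Y\le X\ell$.

Insert the inductive bound. Each resulting term is a power of $Y$ times a constant, so it is largest at an endpoint. At the lower endpoint all $Ya'_j$ are $O(1)$. There we obtain $O(Xx_m^{m/2})$, which occurs in \eqref{lagrbound}. The terms that increase with $Y$ come from $(Ya'_j)^{m-j}$ with $j<m/2$, and from $Y(Ya'_{m-1})^{(m-1)/2}$. At $Y=X\ell$ the latter gives
\[
X^2x_m^{(m-1)/2}\le X^{m+1}+Xx_m^{m/2}.
\]
The former gives $X^{m+1-j}\ell_1^{-j}(\ell_2\cdots\ell_{j+1})^{-(m-j)}$. For $j=0$ this is $x_0^{m+1}$. For $1\le j<m/2$ its ratio to $x_j^{m+1-j}$ is
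\[
\ell_1^{m+1-2j}\ell_2\cdots\ell_j\,\ell_{j+1}^{-(m-j)}\ll1 .\qedhere
\]
\end{proof}

\section{Bounding Hecke returns using a height function}\label{average}

Again $m=2n$. Give $V\oplus V$ the Hermitian form $|v_1|^2-|v_2|^2$. Its imaginary part is the symplectic form $\omega\oplus(-\omega)$. Its isometry group $\U(n,n)$ has the maximal compact subgroup $\mc K=K\times K$, with Haar probability measure $d\kappa$. Let $a(R)\in\U(n,n)$ act by $R^{-1}$ on the diagonal $\{(v,v)\}$ and by $R$ on the antidiagonal $\{(v,-v)\}$. For $1\le j\le m$ put
\begin{equation}\label{theta}
\theta_j=\frac{m+j-2}{m(m-1)} .
\end{equation}
Thus $\theta_1=1/m$ and $\theta_m=2/m$. We have
\begin{equation}\label{thetaineq}
(m+1-j)\theta_j\le1,\qquad\theta_j\le j/m,\qquad(m-j/2)\theta_j\ge1\ \text{ if }j\ge2 .
\end{equation}
These inequalities say that $(j-1)(j-2)$, $(j-1)(m-2)$ and $(j-2)(m-j)$ are non-negative.

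\subsection{A single subspace}

\begin{lem}\label{contract}
Let $W\subset V\oplus V$ be a real subspace of dimension $1\le j\le m$, and let $\zeta$ be a unit vector in $\bigwedge^jW$. For $R\ge2$,
\[
\int_{\mc K}|a(R)\kappa\zeta|^{-1/\theta_j}\,d\kappa\ll\log R,
\]
uniformly in $W$.
\end{lem}

\begin{proof}
Put $q=\lceil j/2\rceil$, $s=m-q\ge n$ and $y=R^{-2}$. Let $b_l=2(n-l)+1$, so that $b_1+\dots+b_q=q(m-q)$. Let $M=\binom{M_1}{M_2}$ be the complex $2n\times s$ matrix whose columns are independent standard Gaussian vectors in $W$.

The map $Ra(R)\kappa$ does not decrease lengths. So a Gaussian vector in $W$ is sent into the unit ball with probability $\gg(R^j|a(R)\kappa\zeta|)^{-1}$. Taking $\kappa=(\kappa_1,\kappa_2)$ at random as well, we obtain
\begin{equation}\label{gauss}
\int_{\mc K}|a(R)\kappa\zeta|^{-s}d\kappa\ll R^{js}\,\mathbb P\big(\|\kappa_1M_1-\kappa_2M_2\|\le2sy\big).
\end{equation}

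First fix $M$ and $\kappa_2$. Write $\sigma_1\ge\sigma_2\ge\cdots$ for complex singular values, and let $f_l$ be the left singular vectors of $M_1$. The event in \eqref{gauss} confines $\kappa_1f_l$ to a ball of radius $O(y/\sigma_l(M_1))$. Given its predecessors, $\kappa_1f_l$ is uniform on a sphere of dimension $b_l$. If the event is not empty, then also $\sigma_l(M)\ll\sigma_l(M_1)+y$. So its probability is
\begin{equation}\label{sing}
\ll\prod\nolimits_{l\le q}\min(1,y/\sigma_l(M))^{b_l}.
\end{equation}

Choose coordinates $z_l$ for $W$ as in Section~\ref{notation}(8). Let $u_l$ be the distance of the row $z_l(M)\in\C^s$ from the complex span of the preceding rows. For $I\subset\{1,\dots,q\}$ the product $\prod_{l\in I}u_l$ is at most the volume spanned by the rows indexed by $I$. It is therefore $\ll\sigma_1(M)\cdots\sigma_{\#I}(M)$. Hence
\[
\prod\nolimits_{l\le l_0}\max(u_l,y)\ll\prod\nolimits_{l\le l_0}\max(\sigma_l(M),y)\qquad(l_0\le q).
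\]
As the $b_l$ decrease, we may replace $\sigma_l(M)$ by $u_l$ in \eqref{sing}.

The joint density of our $j$ real coordinates is bounded by a constant times a product of Gaussian densities. So we may treat them as independent Gaussians. Condition on the rows before the $l$-th. If $2l\le j$, then $u_l\le t$ has probability $\ll t^{2(s-l+1)}$, and $2(s-l+1)>b_l$. If $j$ is odd and $l=q$, then the row has the form $zv+v'$, where $v'$ and $z$ are fixed, $|z|\ge1$, and $v$ is a real Gaussian vector. The relevant orthogonal projection $\Pi$ has complex rank at least $s-q+1=b_q$. Since $\Re\Pi\ge\Pi/2$, the probability of $u_q\le t$ is $\ll t^{b_q}$.

Integrating over the rows from last to first, we see that the probability in \eqref{gauss} is $\ll y^{q(m-q)}\log R$. Put $s'=2q(m-q)/j\ge s$. Since $|a(R)\kappa\zeta|\ge R^{-j}$, it follows that
\[
\int_{\mc K}|a(R)\kappa\zeta|^{-s'}d\kappa\ll R^{js'-2q(m-q)}\log R=\log R .
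\]
For $j=1$ we have $s'=2m-2\ge1/\theta_1$. For $j\ge2$ we have $s'\ge m-j/2\ge1/\theta_j$. H\"older's inequality completes the proof.
\end{proof}

\subsection{All subspaces}
For a self-dual lattice $\Delta\subset V\oplus V$ put
\[
\Phi(\Delta)=\max\big(1,\alpha_1^{1/\theta_1},\dots,\alpha_m^{1/\theta_m}\big).
\]

\begin{prop}\label{margulis}
For $R\ge1$ we have $\int_{\mc K}\Phi(a(R)\kappa\Delta)\,d\kappa\ll_{n,\epsilon}R^\epsilon\,\Phi(\Delta)$.
\end{prop}

\begin{proof}
Fix a large $R_0$. Below, $C$ denotes constants which depend only on $n$. For $0\le l\le2m$ put
\[
\psi_l=\log\alpha_l-(m+1)\,l(2m-l)\log R_0 ,
\]
and define $f$ by $\log f=\max(0,\psi_1/\theta_1,\dots,\psi_m/\theta_m)$. Then $f\asymp_{R_0}\Phi$. Extend \eqref{theta} to $j=0$ by the same formula, and put $\theta_{2m-j}=\theta_j$. The sequence $\theta_l$ is non-negative and concave, and $\psi_l\le\theta_l\log f$ for all $l$.

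Let $W_j$ be a subspace attaining $\alpha_j(\Delta)$, and let $b=a(R_0)\kappa$. Suppose that $\log f(b\Delta)=\psi_j(b\Delta)/\theta_j$, and that $\alpha_j(b\Delta)$ is attained by $bW$. We claim that $W=W_j$. Otherwise $i=j-\dim(W\cap W_j)\ge1$. Since $|bW_j|\le R_0^{2m}|bW|$, the lattice $b\Delta$ satisfies $\alpha_{j-i}\alpha_{j+i}\ge R_0^{-2m}\alpha_j^2$. Thus
\[
\psi_{j-i}+\psi_{j+i}\ge2\psi_j+(2(m+1)i^2-2m)\log R_0>2\psi_j .
\]
But by concavity $\psi_{j-i}+\psi_{j+i}\le2\theta_j\log f=2\psi_j$. This proves the claim. Applying Lemma~\ref{contract} to $W_1,\dots,W_m$, we obtain
\begin{equation}\label{onestep}
\int_{\mc K}f(a(R_0)\kappa\Delta)\,d\kappa\le C(\log R_0)f(\Delta).
\end{equation}

Let $I(b)=\int_{\mc K}f(b\kappa\Delta)\,d\kappa$. This is a bi-$\mc K$-invariant function on $\U(n,n)$. If $\|\kappa-1\|\le1/2$, then $b=a(R_0)\kappa a(R)$ has norm at most $R_0R$ and stretches the antidiagonal by at least $R_0R/2$. By the Cartan decomposition, $b\in\mc Kb'a(R_0R)\mc K$ with $\|b'^{\pm1}\|\le2$. Hence $I(a(R_0R))\le CI(b)$. Integrating over such $\kappa$ and using \eqref{onestep}, we get
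\[
I(a(R_0R))\le C(\log R_0)\,I(a(R)).
\]
Choose $R_0$ with $C\log R_0\le R_0^\epsilon$ and iterate.
\end{proof}

\subsection{Proof of Theorem~\ref{count}}
Take $\Delta=\Lambda\oplus\Lambda'$, so that $\Phi(\Delta)\ll1$. The graph $L_x=\{(v,xv)\}$ is a rational Lagrangian. It determines $\gamma$, and $L_x\cap\Delta$ is the graph of $x$ on $\Lambda_x$.

Suppose that $\dist(\gamma Z,Z')\le R^{-2}$. On a set of $\kappa\in\mc K$ of measure $\gg R^{-2n^2}$ we have $\|\kappa_1-\kappa_2x\|\ll R^{-2}$, and hence
\begin{equation}\label{shrink}
|a(R)\kappa(v,xv)|\ll|v|/R\qquad(v\in V).
\end{equation}
For these $\kappa$ the Lagrangian $a(R)\kappa L_x$ has covolume at most $X=CNR^{-m}$, with a suitable constant $C\ge1$. So the number of $\gamma$ is
\begin{equation}\label{unfold}
\ll R^{2n^2}\int_{\mc K}E(a(R)\kappa\Delta,X)\,d\kappa .
\end{equation}
In \eqref{lagrbound} we have $x_0=X$ and $x_j\le X\Phi^{\theta_j}$ for $j\ge1$. By \eqref{thetaineq}, each monomial there is bounded by an expression
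\begin{equation}\label{mono}
X^a\Phi^b\qquad\text{with }a\le m+1,\ b\le1 .
\end{equation}
Also $x_m\ll XR^m\ll N$.

We may enlarge $\delta$ so that $\delta\ge N^{-1/n}$. Take $R=\delta^{-1/2}$. Then $X=CN\delta^n\ge1$. By Proposition~\ref{margulis}, the quantity \eqref{unfold} is
\[
\ll N^\epsilon\delta^{-n^2}(N\delta^n)^{2n+1}=N^{2n+1+\epsilon}\delta^{n(n+1)}.
\]
This proves the theorem. \qed

\subsection{Two further consequences}

\begin{lem}\label{long}
Let $n\ge2$, $R=N^{1/m}$ and $\delta\le R^{-3}$. Among the matrices counted in Theorem~\ref{count}, only $O(N^{n-1/50+\epsilon})$ satisfy $\lambda_m(\Lambda_x)>R^{1.1}$.
\end{lem}

\begin{proof}
Use \eqref{unfold} with $R^{1.1}$ in place of $R$, so that $X\asymp N^{-1/10}$. The first $m-1$ minima of $\Lambda_x$ have product $\ll NR^{-1.1}$. By \eqref{shrink} we may therefore restrict the integral to the set where $\alpha_{m-1}\gg1/X$. There $\Phi\gg X^{-s}$ with $s=1/\theta_{m-1}$, so \eqref{mono} is $\ll X^{s+a-sb}\Phi$.

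A factor $x_j$ contributes at least $(m-1-j)/(2m-3)$ to $a-sb$. For every monomial in \eqref{lagrbound} this gives $a-sb\ge-1/(2m-3)$. Thus
\[
s+a-sb\ge\frac{m^2-m-1}{2m-3}\ge n+\frac15 .
\]
So the count is $\ll R^{2.2n^2}X^{n+1/5}N^\epsilon\ll N^{n-1/50+\epsilon}$.
\end{proof}

\begin{lem}\label{pairs}
For $U\gg1$ there are $O(U^{4n-2+\epsilon})$ pairs $(u,u')\in\Lambda\times\Lambda'$ with $|u|\asymp U$ and $|u|-|u'|\ll1/U$.
\end{lem}

\begin{proof}
For each pair, $|a(U)\kappa(u,u')|\ll1$ on a set of $\kappa$ of measure $\gg U^{-2(2n-1)}$. A bounded ball contains $O(\Phi)$ lattice points. Now apply Proposition~\ref{margulis}.
\end{proof}

\section{Counting returns with a prescribed vector}

From now on we are in the setting of Theorem~\ref{inverse}, and we identify $\gamma\in\mc S$ with $x=g^{-1}\gamma g$. Put $R=N^{1/m}$. We may assume that $R$ is large. Let $A\ge5$ be an absolute constant, to be fixed in Section~\ref{cm}. We take $c_1=2/(3A)$, so that $\delta\le R^{-3A}$.

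Let $u\in\Lambda_x$ be primitive. Put $e=iu/|u|$, and let $V_0$ be the orthogonal complement of $\C u$. For $v\in V$ write $v\equiv v_1e+v_0\pmod{\R u}$ with $v_1\in\R$ and $v_0\in V_0$. We call $v\in\Lambda_x\setminus\Z u$ a \emph{$\rho$-partner} of $u$ if
\[
|v_1|\le\rho,\qquad|v_0|\le R^{-A}.
\]

\begin{prop}\label{vector}
Let $u,u'\in\Lambda$ and $1\ll\rho\le R^2$, with $0<|u|\rho\ll R^{2.7}$. Consider the $x\in\mc S$ such that $xu=u'$, the vector $u$ is primitive in $\Lambda_x$ and has no $\rho$-partner, and
\[
\lambda_1(\Lambda_x)^3\gg|u|\rho,\qquad\lambda_m(\Lambda_x)\le R^{1.1}.
\]
Their number is $O(\Upsilon^{n-1})$, where $\Upsilon=N/(|u|\rho)$.
\end{prop}

\begin{proof}
\emph{Step 1: a common convex body.} Put $q=\lfloor n/2\rfloor\le n-2$ and $r=\Upsilon^{1/2q}$. As $n\ge3$ and $n-1\le2q\le n$, we have $R^{1.1}\ll r\ll R^3$. Put $\rho'=R^A\rho\ge r$. Identify $V_0$ with $\C^{n-1}$. For $\xi$ in a small fixed ball about $0$ in $\operatorname{End}_\C(V_0)$ define $B=B(\xi)$ by
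\[
B^*=\diag(r,\dots,r,1,\dots,1)\,(1+\xi),
\]
where $r$ occurs $q$ times. Then $\|B^{-1}\|\le2$ and $|\det_\C B|^2\asymp\Upsilon$.

Every decomposable $\zeta\in\bigwedge^l_\R V_0$ satisfies
\begin{equation}\label{expand}
\sup\nolimits_\xi|B^*\zeta|\gg r^{\min(l,2q)}|\zeta| .
\end{equation}
Indeed, for $\zeta\ne0$ the coordinate of $(1+\xi)\zeta$ along the first $l$ real basis vectors is a non-zero polynomial in $\xi$, by Section~\ref{notation}(8). Uniformity in $\zeta$ follows by compactness.

Let $\bar\Lambda$ be the projection of $\Lambda_x$ to $\R e\oplus V_0$. Let $\psi(\xi)$ act by $\rho'$ on $\R e$ and by $B^*$ on $V_0$. We check the hypothesis of Section~\ref{notation}(7) for the dual lattice $\bar\Lambda^*\subset\Lambda_x^*$. Represent a primitive sublattice of rank $l$ by $\zeta=\zeta_0+e\wedge\zeta_1$, with $\zeta_0,\zeta_1$ decomposable in $\bigwedge V_0$. Its annihilator $W\subset\Lambda_x$ has rank $m-l$ and contains $u$, and $|\zeta|\asymp|W|/N$. By \eqref{expand},
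\[
\sup\nolimits_\xi|\psi(\xi)\zeta|\gg r^{\min(l,2q)}|\zeta_0|+\rho'r^{\min(l-1,2q)}|\zeta_1|\ge r^{\min(l,2q)}|\zeta| .
\]
This is $\gg1$ in each of the following cases.
\begin{itemize}
\item If $l\le2q$, then $|\zeta|\gg R^{-1.1l}$ by transference.
\item If $2q<l\le m-3$, then $|W|\gg\lambda_1(\Lambda_x)^3\gg|u|\rho$, so $|\zeta|\gg1/\Upsilon$.
\item If $l=m-2$, then $W=\Z u+\Z v$ for some $v$. We have $|\zeta_0|\asymp|v_1||u|/N$ and $|\zeta_1|\asymp|v_0||u|/N$. So the supremum is $\gg|v_1|/\rho+R^A|v_0|$. This exceeds $1$, because $v$ is not a $\rho$-partner.
\item If $l=m-1$, then $\zeta_0=0$, and the supremum is $\gg\rho'\Upsilon|u|/N=R^A$.
\end{itemize}
Thus for each $x$ we have $\lambda_1(\psi(\xi)\bar\Lambda^*)\gg1$ for at least half of all $\xi$. By Fubini's theorem a single $\xi$ serves for at least half of the $x$. We fix this $\xi$ and keep only those $x$. By transference, each $\Lambda_x$ then contains a basis of $V$, including $u$, whose members satisfy
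\begin{equation}\label{basis}
|v|\ll\rho',\qquad|B^{-1}v_0|\ll1 .
\end{equation}

\emph{Step 2: separation.} Fix one of the remaining elements, say $x_0$. Each $x_0^{-1}x$ fixes $u$ and is within $O(\delta)$ of $K$. So it is within $O(\delta)$ of some $\kappa_x\in\U(V_0)$. Let $v\in\Lambda_x$ and $v'\in\Lambda_{x'}$ satisfy \eqref{basis}. Then the integer $\omega(v,v')-\omega(xv,x'v')$ equals
\[
\omega\big(v,(1-x^{-1}x')v'\big)\ll\|B^*(1-\kappa_x^{-1}\kappa_{x'})B\|+\delta\rho'^2 .
\]
Here $\delta\rho'^2\le R^{-1}$. Put
\[
\mc O_t=\{\kappa\in\U(V_0):\|B^*(1-\kappa)B\|\le t\}.
\]
If $t$ is a small constant and $\kappa_x^{-1}\kappa_{x'}\in\mc O_{3t}$, then all these integers vanish, and so $x=x'$.

The set $\mc O_t$ is closed under inversion. Since $\|B^{-1}\|\le2$, the identity
\[
1-\kappa\kappa'=(1-\kappa)+(1-\kappa')-(1-\kappa)(1-\kappa')
\]
shows that $\mc O_t\mc O_t\subset\mc O_{3t}$. Hence the sets $\kappa_x\mc O_t$ are disjoint. Finally, $\mc O_t$ contains $\exp(B^{*-1}SB^{-1})$ for all skew-Hermitian $S$ with $\|S\|\le t/2$. So its measure is $\gg|\det_\C B|^{-2(n-1)}\asymp\Upsilon^{-(n-1)}$.
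\end{proof}

\begin{cor}\label{partners}
For all but $O(N^{n-1/60})$ elements $x\in\mc S$, the lattice $\Lambda_x$ has a basis $u_1,\dots,u_m$ of lengths $\ll R^{1.1}$ such that every $u_j$ and every $u_j+u_l$ with $j\ne l$ has an $R^{1.6}$-partner.
\end{cor}

\begin{proof}
By Lemma~\ref{long} we may assume that $\lambda_m(\Lambda_x)\le R^{1.1}$. Note that Lemma~\ref{pairs} applies to $(u,xu)$ whenever $u\in\Lambda_x$ and $0<|u|\ll R^{1.1}$.

A shortest vector $u$ has no $|u|/2$-partner. So by Proposition~\ref{vector} and Lemma~\ref{pairs}, the number of $x$ with $\lambda_1(\Lambda_x)\asymp U\le R^{0.9}$ is
\[
\ll U^{4n-2+\epsilon}(N/U^2)^{n-1}\ll N^{n-1/10+\epsilon}.
\]
Hence we may also assume that $\lambda_1(\Lambda_x)\ge R^{0.9}$.

Now Proposition~\ref{vector} applies with $\rho=R^{1.6}$ and $|u|\asymp U\ll R^{1.1}$. The number of $x$ for which some primitive vector of this length has no $\rho$-partner is
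\[
\ll U^{4n-2+\epsilon}\big(N/(UR^{1.6})\big)^{n-1}\ll N^{n+\epsilon}R^{-0.3n+0.5}\le N^{n-1/15+\epsilon}.
\]
Sum over dyadic $U$ and take a reduced basis.
\end{proof}

\section{Complex multiplication: proof of Theorem~\ref{inverse}}\label{cm}

Call $x\in\mc S$ \emph{good} if it has the property in Corollary~\ref{partners}. We write $a\approx b$ if $a-b\ll R^{-A+O(1)}$. We call a rational number \emph{simple} if its numerator and denominator are $\ll R^{O(1)}$. Each statement below is reached in an absolutely bounded number of steps, so all the exponents $O(1)$ are absolute. We fix $A$ larger than all of them. Then two integers with $a\approx b$ are equal.

\subsection{Frames}
A \emph{frame} consists of a real number $\tau$ with $R^{-O(1)}\ll|\tau|\ll R^{O(1)}$, and vectors $v_j,w_j\in\Lambda$ $(1\le j\le m)$ of length $\ll R^{O(1)}$, such that the $v_j$ form a basis of $V$ and
\[
w_j\approx i\tau v_j .
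\]
Its endomorphism is the real linear map with $v_j\mapsto w_j$. This map is rational with respect to $\Lambda$.

\begin{lem}\label{exist}
For every good $x$ there is a frame whose vectors lie in $\Lambda_x$.
\end{lem}

\begin{proof}
Let $u_j'$ and $u'_{jl}$ be partners of $u_j$ and $u_j+u_l$. We may take them of length $\ll R^2$. Thus
\[
u_j'\approx z_ju_j,\qquad u'_{jl}\approx z_{jl}(u_j+u_l)
\]
with complex numbers $z_j,z_{jl}\ll R^2$. A non-zero exterior product of vectors of $\Lambda$ has length $\gg1$. So the imaginary parts of $z_j$ and $z_{jl}$ are $\gg R^{-O(1)}$ in absolute value.

Suppose that $u_l\notin\Q u_j+\Q u_j'$. Then $|u_j\wedge u_j'\wedge u_l|\gg1$, so $u_l$ has distance $\gg R^{-O(1)}$ from $\C u_j$. It follows that $u_j,u_j',u_l,u_l'$ are independent over $\R$. Their exterior product with $u'_{jl}$ is $\approx0$, and hence is zero. By Cramer's rule for a non-zero minor of size four,
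\[
u'_{jl}=au_j+bu_j'+a'u_l+b'u_l'
\]
with simple coefficients. Comparing the components along $\C u_j$ and $\C u_l$ gives
\[
z_{jl}\approx a+bz_j\approx a'+b'z_l ,
\]
and in particular $bb'\neq0$.

For each $j$, at most one $l\ne j$ fails our supposition. As $m\ge6$, every index is therefore linked to $1$ in at most two steps. Thus $z=z_1$ satisfies $z\approx a_j+b_jz_j$ for all $j$, with $a_j,b_j$ simple. So there are positive integers $q_j\ll R^{O(1)}$ such that $zq_ju_j$ is $\approx$ a vector of $\Lambda_x$.

Choose $l$ with $\omega(u_1,u_l)\ne0$, and put $Q=2q_l\omega(u_1,u_l)$. Then
\[
Q\,\Re z=\omega(zu_1,q_lu_l)+\omega(u_1,zq_lu_l)
\]
is $\approx$ an integer. Hence we may take $\tau=\Im z$ and $v_j=Qq_ju_j$.
\end{proof}

\begin{lem}\label{unique}
The endomorphisms $J_1,J_2$ of two frames are non-zero rational multiples of one another. They are equal if the frames have the same $\tau$. Moreover $\omega(J_1v,v')=-\omega(v,J_1v')$, and $J_1^2$ is a negative rational scalar.
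\end{lem}

\begin{proof}
Let the frames be $(\tau,v_j,w_j)$ and $(\tau',v_j',w_j')$. The integer arrays $a_{jl}=\omega(w_j,v_l')$ and $b_{jl}=-\omega(v_j,w_l')$ are non-zero and satisfy $\tau'a_{jl}\approx\tau b_{jl}$. So all the minors $a_{jl}b_{j'l'}-a_{j'l'}b_{jl}$ vanish. Thus $b=\vartheta a$ with $\vartheta\in\Q^\times$, and $\vartheta=1$ if $\tau=\tau'$. In other words,
\[
\vartheta\,\omega(J_1v,v')=-\omega(v,J_2v')\qquad(v,v'\in V).
\]
Taking the two frames to be the same shows that $J_1$ is skew for $\omega$. In general it then follows that $J_2=\vartheta J_1$.

The same argument applies to $\omega(w_j,w_l)\approx\tau^2\omega(v_j,v_l)$. It gives $\omega(J_1v,J_1v')=D_1\omega(v,v')$ with a rational number $D_1\approx\tau^2$. Hence $J_1^2=-D_1<0$.
\end{proof}

\subsection{End of the proof}
If there is no good element, take $J$ to be the matrix of $\omega$ and $D=1$. Then (i) follows from Corollary~\ref{partners}. Otherwise fix one frame, with endomorphism $J_1$, and put $J=[\Lambda:\sum\Z v_j]\,J_1$. Then $J\Lambda\subset\Lambda$, and $J^2=-D$ with a positive integer $D\ll N^{O(1)}$. We identify $J$ with the integral matrix $gJg^{-1}$.

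Let $x$ be good, and let $(\tau,v_j,w_j)$ now be the frame given by Lemma~\ref{exist}, with endomorphism $J_x$. Since $x$ is within $O(\delta)$ of $K$, the triple $(\tau,xv_j,xw_j)$ is also a frame. Its endomorphism is $xJ_xx^{-1}$. By Lemma~\ref{unique}, $x$ commutes with $J_x$, and hence with $J$. This proves (i).

For (ii), let $x\in\mc S$ have height $h$ and commute with $J$. As $x$ is bounded, the lattice $x^{-1}\Lambda$ determines $x$ up to $O(1)$ choices. This lattice is self-dual and $J$-stable, and it agrees with $\Lambda$ at the primes not dividing $h$.

Let $p\mid h$. Since $p\nmid2D$ and $J$ is skew for $\omega$, the lattice $\Lambda\otimes\Z_p$ is a unimodular Hermitian lattice of rank $n$ over the unramified quadratic algebra $\Z_p[J]$. The self-dual $J$-stable lattices form one orbit under the corresponding unramified unitary group. By the Cartan decomposition, the position of such a lattice relative to $\Lambda\otimes\Z_p$ is given by integers $\mu_1\ge\dots\ge\mu_n$, where $\mu_j=-\mu_{n+1-j}$ if $p$ is inert. In both the split and the inert case, $\sum|\mu_j|=v_p(h)$. The number of lattices in a given position is (see \cite{Mac})
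\[
\ll_np^{\sum_j(n+1-2j)\mu_j}\le p^{(n-1)v_p(h)},
\]
and there are at most $(2v_p(h)+1)^n$ positions. Multiplying over $p\mid h$ gives $O(h^{n-1+\epsilon})$. This proves Theorem~\ref{inverse}, and with it Theorem~\ref{main}. \qed

\begin{thebibliography}{BHMM}

\bibitem[Be]{Be} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. 175 (2012).

\bibitem[Bl]{Bl} V. Blomer, \emph{On the size of Ikeda lifts}, Manuscripta Math. 148 (2015).

\bibitem[BHMM]{BHMM} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for $\mathrm{GL}(n)$ and generalized spherical functions}, arXiv:2609.19121.

\bibitem[BM]{BM} V. Blomer and P. Maga, \emph{Subconvexity for sup-norms of automorphic forms on $\mathrm{PGL}(n)$}, arXiv:1405.6691.

\bibitem[BP]{BP} V. Blomer and A. Pohl, \emph{The sup-norm problem on the Siegel modular space of rank two}, Amer. J. Math. 138 (2016).

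\bibitem[B\"o]{Bo} S. B\"ocherer, \emph{\"Uber die Funktionalgleichung automorpher $L$-Funktionen zur Siegelschen Modulgruppe}, J. Reine Angew. Math. 362 (1985).

\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[CL]{CL} J. Cogdell and W. Luo, \emph{The Bergman kernel and mass equidistribution on the Siegel modular variety}, Forum Math. 23 (2011).

\bibitem[CMS]{CMS} F. Comtat, J. Marzec-Ballesteros and A. Saha, \emph{Bounds on Fourier coefficients and global sup-norms for Siegel cusp forms of degree $2$}, arXiv:2307.07376.

\bibitem[Da]{Das} S. Das, \emph{$L^\infty$-sizes of the spaces Siegel cusp forms of degree $n$ via Poincar\'e series}, arXiv:2406.19335.

\bibitem[DK]{DK} S. Das and H. Krishna, \emph{Bounds for the Bergman kernel and the sup-norm of holomorphic Siegel cusp forms}, arXiv:2206.02190.

\bibitem[DS]{DS} S. Das and J. Sengupta, \emph{$L^\infty$ norms of holomorphic modular forms in the case of compact quotient}, Forum Math. 27 (2015).

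\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[FMT]{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\bibitem[Ga]{Ga} P. Garrett, \emph{Pullbacks of Eisenstein series; applications}, in: Automorphic forms of several variables, Birkh\"auser, 1984.

\bibitem[Gi]{Gi} N. Gillman, \emph{Explicit subconvexity savings for sup-norms of cusp forms on $\mathrm{PGL}_n(\R)$}, arXiv:1904.12554.

\bibitem[Gr]{Gr} B. Gross, \emph{On the Satake isomorphism}, in: Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

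\bibitem[Kl]{Kl} H. Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge Univ. Press, 1990.

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[MZ]{MZ} P. Maga and G. Z\'abr\'adi, \emph{The sup-norm problem for automorphic cusp forms of $\mathrm{PGL}(n,\Z[i])$}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem[Ma]{Ma} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.

\bibitem[Xi]{Xia} H. Xia, \emph{On $L^\infty$ norms of holomorphic cusp forms}, J. Number Theory 124 (2007).

\end{thebibliography}
\end{document}
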